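\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{maintheorem}[subsubsection]{Main Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{ques}[subsubsection]{Question}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
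\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LS}}

\title[Rational forms of exceptional groups]{Rational forms of exceptional groups\\ as motivic Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C15, 14D07, 11F80, 20G41}
\keywords{exceptional groups, motives, rigid local systems}

\begin{document}

\begin{abstract}
Every simple $\QQ$-group of type $G_2$, $F_4$ or $E_8$ with non-compact group of real points is shown to be the motivic Galois group, in Andr\'e's sense, of infinitely many motives over $\QQ$ with rational coefficients. More generally, each of the ten exceptional real groups allowed by Hodge theory has a $\QQ$-form with this property (over $\QQ(\sqrt{-2})$ in type $E_6$). This extends Yun's theorem on the split groups of type $G_2$, $E_7$ and $E_8$. The forms are found through a closed formula for the Hodge cocharacter in certain families of rigid local systems.
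\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Serre's question for rational forms}
The Galois group of a motive with rational coefficients is a reductive group over $\QQ$. Serre \cite[\S8]{Se} asked which groups occur, and singled out the types $G_2$ and $E_8$. Yun \cite{Yun} realized the split adjoint groups of type $G_2$, $E_7$ and $E_8$. Since a type does not determine a group over $\QQ$, the following remains.

\begin{ques}\label{q}
Which $\QQ$-forms of the exceptional groups are motivic Galois groups?
\end{ques}

\subsubsection{Conventions}
Motives are Andr\'e's pure motives \cite{An}, with coefficients in $\QQ$. Their Galois groups exist unconditionally. Under the standard conjectures, which are assumed in the description of the motives in \cite{Yun}, they are Grothendieck's motives. A group ``of exceptional type'' is absolutely simple. We write $U=\PP^1-\{0,1,\infty\}$.

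\subsubsection{The restriction from Hodge theory}\label{sss:nec}
Suppose that a $\QQ$-group $\bG$ of exceptional type is the algebraic monodromy group of a $\QQ$-local system of geometric origin. Then $\bG$ is normal in the generic Mumford--Tate group \cite{An2}, so $\bG_\RR$ has a compact maximal torus. The monodromy is infinite and preserves a lattice, so $\bG_\RR$ is not compact. This leaves ten real forms:
\begin{equation}\label{ten}
\begin{gathered}
G_{2(2)},\quad F_{4(4)},\quad F_{4(-20)},\quad E_{6(2)},\quad E_{6(-14)},\\
E_{7(7)},\quad E_{7(-5)},\quad E_{7(-25)},\quad E_{8(8)},\quad E_{8(-24)}.
\end{gathered}
\end{equation}
The same restriction applies to Mumford--Tate groups of polarizable Hodge structures, and so, under the Hodge conjecture, to motivic Galois groups.

\subsection{Main results}
All ten forms occur without any extension of the coefficient field.

\begin{maintheorem}\label{main}
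Let $G_\RR$ be an adjoint group in the list \eqref{ten}. Put $k=\QQ(\sqrt{-2})$ in type $E_6$, and $k=\QQ$ otherwise. There are a $\QQ$-form $\bG$ of $G_\RR$, an integer $N$, and a homomorphism $\pi_1(U(\CC))\to\bG(\QQ)$ which extends, for every prime $\ell$, to
\[
\rho_\ell:\pi_1(U_{\cO_k[1/\ell N]})\to\bG(\QQ_\ell)
\]
with the following properties.
\begin{enumerate}
\item On every geometric fiber over $\cO_k[1/\ell N]$, the image of $\rho_\ell$ is Zariski dense.
\item For every $x\in U(k)$ there is a motive $M_x$ over $k$ whose $\ell$-adic realization, for each $\ell$, is the adjoint representation of the specialization $\rho_{\ell,x}$.
\item Fix $\ell$. For all but finitely many $x\in U(k)$, the image of $\rho_{\ell,x}$ is Zariski dense and the motivic Galois group of $M_x$ is $\bG$. These $\rho_{\ell,x}$ fall into infinitely many isomorphism classes.
\end{enumerate}
If $G_\RR$ is split, so is $\bG$.
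\end{maintheorem}

The cases $G_{2(2)}$, $E_{7(7)}$ and $E_{8(8)}$ contain the Main Theorem of \cite{Yun}, and remove the passage to $\QQ(i)$ made there for $E_7$. By the Hasse principle \cite[Chapter 6]{PR}, a $\QQ$-group of type $G_2$, $F_4$ or $E_8$ is determined by its real form. So Question \ref{q} has the following answer in these types, which is sharp in the sense of Section \ref{sss:nec}.

\begin{cor}
Let $\bG$ be any $\QQ$-group of type $G_2$, $F_4$ or $E_8$. It is the algebraic monodromy group of a $\QQ$-local system of geometric origin if and only if $\bG(\RR)$ is not compact. In that case it is the motivic Galois group of infinitely many motives over $\QQ$.
\end{cor}

\subsubsection{Known cases}
Dettweiler and Reiter \cite{DR} treated split $G_2$ before \cite{Yun}. Guralnick, L\"ubeck and Yu \cite{GLY} found a rigid triple in $F_4$, to which F\ae rgeman's theorem \cite{Fa} on the motivicity of rigid local systems applies. These local systems, like Yun's, have a regular unipotent local monodromy, which forces the group to be quasi-split. Six of the forms \eqref{ten} are not quasi-split. Motives of type $E_6$ were constructed in \cite{BC}. Kr\"amer, Litt and Maculan \cite{KLM} obtained families of them, with trace fields $\QQ(\zeta_n)$ for large $n$.

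\subsection{The case of type $E_8$}
Consider the equation $g_0g_1g_\infty=1$ in $E_8(\CC)$, where $g_1$ is a root element, $g_\infty$ has order $5$ and centralizer of type $A_4+A_4$, and $g_0$ is subregular. If $g_0$ is unipotent, there is one irreducible solution up to conjugacy, and it lies in the split $\QQ$-form. Suppose instead that the semisimple part of $g_0$ is the regular element of order $19$ in the subgroup $E_7$. There is again one solution. It lies in the $\QQ$-form of $E_{8(-24)}$, and its adjoint local system has Hodge numbers $(1,56,134,56,1)$.

\subsection{The general construction}
The proof has three steps.

\noindent\textbf{Step I.} We fix the classes of $g_1$ and $g_\infty$ and let the eigenvalues of $g_0$ vary. The Hodge cocharacter is constant between certain walls. Adding its jumps along a closed path shows both that the solution is unique and what the cocharacter is (Theorem \ref{th:formula}).

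\noindent\textbf{Step II.} The solutions are of geometric origin (Theorem \ref{th:origin}). Uniqueness lets us descend the coefficient field and the base field (Proposition \ref{p:descent}).

\noindent\textbf{Step III.} We choose ten rational classes, compute the real forms (Proposition \ref{p:types}), and prove density (Proposition \ref{p:dense}). The Main Theorem is deduced in Section \ref{ss:image}.

\subsubsection{Sources of the method}
Theorem \ref{th:formula} is modelled on Levelt's theorem \cite{BH} and on the Corti--Golyshev formula for hypergeometric Hodge numbers, proved by Fedorov \cite{Fe}. The $E_6$ and $E_7$ data, their walls, and the identity \eqref{sumrule} were suggested by the free-field fixtures in \cite{CDT,CDTZ}; nothing from physics is used in the proofs. Theorem \ref{th:origin} is a case of F\ae rgeman's theorem. As the preprint \cite{Fa} relies on forthcoming work, we include a proof. It uses his idea of splitting off an isolated point by the spectral action, but needs only the unramified theory for $\GL_n$.

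\subsection{What remains open}
In types $E_6$ and $E_7$ each real form has infinitely many $\QQ$-forms. We realize one of them, and do not know whether all occur. We also do not reach the base field $\QQ$ in type $E_6$.

\section{The rigid triples}

\subsection{Group-theoretic data}
Let $G$ be a simply connected simple complex group of rank $r$, with maximal torus $T$, roots $\Phi$ and Weyl group $W$. We use Bourbaki's numbering and give short coroots squared length $2$. Put $e(x)=\exp(2\pi ix)$. A homomorphism $\rho:\pi_1(U(\CC))\to G$ is a triple with $g_0g_1g_\infty=1$. For a local system $V$ on $j:U\hookrightarrow\PP^1$, write $H^i(V)=H^i(\PP^1,j_*V)$. Then
\begin{equation}\label{euler}
\sum_i(-1)^i\dim H^i(V)=2\rk V-\sum_x\rk(g_x-1\,|\,V).
\end{equation}

\subsubsection{Data}
A \emph{datum} consists of a group $G$ from the table below and a unitary element $s\in T$ whose centralizer $L$ has the indicated roots. A tilde denotes short roots. Except in type $E_8$, the group $L$ is a Levi subgroup. The last four columns are explained in Section \ref{sss:walls}.
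\[
\begin{array}{|c|c|c|c|c|c|}\hline
G&L&\varpi&M_\varpi&n&m\\ \hline
D_4&A_1&\omega_1,\omega_3,\omega_4&A_3&0&2\\
D_5&e_1-e_2,\ e_3-e_4&\omega_1;\ \omega_4,\omega_5&D_4;\ A_4&1;\ 0&4;\ 1\\
E_6&A_2+2A_1&\omega_1,\omega_6&D_5&2&2\\
E_7&A_3+A_2+A_1&\omega_7&E_6&5&3\\
E_8&2A_4&\omega_8&E_7&10&4\\
G_2&A_1&\omega_1&A_1&0&2\\ \hline
C_2&\emptyset&\omega_2&\tilde A_1&0&4\\
C_3&\tilde A_1&\omega_1;\ \omega_3&C_2;\ \tilde A_2&0;\ 0&2;\ 2\\
F_4&A_1+\tilde A_2&\omega_1&C_3&1&2\\ \hline
\end{array}
\]
In the first six rows let $\mathcal C$ be the class of long root elements. In the last three let $\mathcal C$ be the class of a non-central involution in $T$ on which all long roots are trivial.

If $G\ne E_8$, put $\fa=\ft_\RR$, $L_0=T$ and $\Phi'=\Phi$. If $G=E_8$, fix a root $\alpha$ and put $\fa=\alpha^\perp\subset\ft_\RR$. In that case let $L_0\supset T$ be the Levi subgroup with roots $\pm\alpha$, and let $\Phi'=\{\gamma\in\Phi:(\gamma,\alpha)\in\{0,1\}\}$. A bar denotes orthogonal projection to $\fa$. The \emph{root hyperplanes} are the loci $\gamma(\lambda)\in\ZZ$ in $\fa$, for $\gamma\in\Phi'$.

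Let $P_0=L_0V_0$ be a parabolic subgroup. For $\lambda\in\fa$, the image of the proper map
\begin{equation}\label{spr}
G\times^{P_0}e(\lambda)V_0\to G
\end{equation}
is the closure of a conjugacy class $\mathcal C(\lambda)$. This class is regular, or subregular if $G=E_8$. The map is an isomorphism over $\mathcal C(\lambda)$; for $E_8$ this is because a subregular Springer fiber in a simply laced group has one line of each type. In every row,
\begin{equation}\label{dim}
\dim\mathcal C(\lambda)+\dim\mathcal C+\dim G/L=2\dim G.
\end{equation}

A \emph{solution at $\lambda$} is a conjugacy class of homomorphisms $\rho$ with reductive Zariski closure, such that $g_0\in\overline{\mathcal C(\lambda)}$, $g_1\in\overline{\mathcal C}$, and $g_\infty$ is conjugate to $s$. It is \emph{irreducible} if its centralizer is finite. By \eqref{euler} and \eqref{dim}, an irreducible solution has $g_0\in\mathcal C(\lambda)$, $g_1\in\mathcal C$ and $H^*(\fg_\rho)=0$.

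\subsubsection{Walls}\label{sss:walls}
Let $\varpi$ be a $W$-conjugate of a weight in the table, with $(\varpi,\alpha)=1$ if $G=E_8$. Let $\varpi^\vee$ be the corresponding conjugate of a fundamental coweight, and $M_\varpi$ its centralizer. A \emph{label} is a pair $(\varpi,s')$, where $s'\in Ws$ centralizes exactly $n$ positive roots of $M_\varpi$ and is taken modulo the Weyl group of $M_\varpi$.

The elements $g_1\in\mathcal C\cap M_\varpi$ that are not central in $M_\varpi$ form one class of $M_\varpi$. Define $c\in\RR/\ZZ$ by $e(c)=\varpi(g_1s')$. The \emph{wall} of the label is
\[
\{\lambda\in\fa:\varpi(\lambda)+c\in\ZZ\}.
\]
Labels come in opposite pairs with the same wall: replace $\varpi$ by $-\varpi$, and for $E_8$ then apply $s_\alpha$.

Each $\varpi$ occurs in $m$ labels, by Lemma \ref{l:levi}. It follows that
\begin{equation}\label{sumrule}
\sum_{\text{labels}}\varpi(v)\,\overline{\varpi^\vee}=\sum_{\gamma\in\Phi'}\gamma(v)\,\overline{\gamma^\vee}\qquad(v\in\fa).
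\end{equation}
Indeed, both sides commute with $W$ (with $W(E_7)$ for $E_8$), so they are scalar operators. In the order of the table, both have traces $48,80,144,252,336,24,16,36,96$.

\subsection{Hodge structures}
A \emph{Hodge structure} on $\rho$ is a polarized complex variation of Hodge structure on $\fg_\rho$, graded by the eigenvalues of $\operatorname{ad}\xi$ for a smooth section $\xi$ of $\fg_\rho$, whose Hodge metric comes at each point from a compact real form. We allow rational Hodge degrees. The conjugacy class of $\xi$ is the \emph{Hodge type}.

On an irreducible local system a variation is unique up to shift \cite[Proposition 1.13]{De}. By the isotypic decomposition, two Hodge structures $\xi,\xi'$ on the same $\rho$ therefore differ by a flat section.

\begin{lemma}\label{l:compact}
Every irreducible solution has a Hodge structure. Any sequence of irreducible solutions with convergent parameters $(\lambda,s)$ has a subsequence which, after conjugation, converges to a solution, the Hodge structures converging locally uniformly.
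\end{lemma}

\begin{proof}
The first part is Simpson's argument \cite{Si}. Take the tame harmonic reduction of $\rho$ to a maximal compact subgroup \cite{Si,BGM}, with Higgs field $\theta$. The local eigenvalues are unitary, so the residues of $\theta$ are nilpotent. Replacing $\theta$ by $t\theta$, $|t|=1$, thus gives a continuous family $\rho_t$ with constant local Jordan forms on $\fg$. By Richardson's lemma, a $\GL(\fg)$-class meets the adjoint group in finitely many classes, each open in the intersection. So the local classes are constant, and $H^1(\fg_\rho)=0$ gives $\rho_t\cong\rho$.

The automorphisms of the parabolic Lie algebra bundle that rescale $\theta$ therefore form an algebraic group surjecting onto $\mathbb G_m$ with finite kernel. Its Lie algebra provides $\xi$ with $[\xi,\theta]=-\theta$.

The roots on which $\xi$ is $0$ or $1$ span $\ft^*$. Otherwise a nonzero element of the center of the centralizer of $\xi$ would commute with $\theta$ and its adjoint, and give a flat section. So only finitely many Hodge types occur, and we may fix the Hodge structure at a base point. By the Schwarz lemma for period maps \cite{Sch}, $|\theta|$ is at most a fixed multiple of the Poincar\'e metric. As in \cite{De}, the period maps then form a normal family and the monodromies are bounded. A limit is a polarized variation, so its monodromy is reductive.
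\end{proof}

\subsubsection{The cocharacter at $0$}
We use Schmid's theory of degenerations \cite{Sch}; for complex variations see \cite{DS,SS}. Let $\cV^{>a}$ be Deligne's extension of $\fg_\rho$ with residue eigenvalues in $(a,a+1]$, the monodromy being $e(-\mathrm{Res})$. At the puncture $0$, identify $\bigoplus_{-1<a\le0}\cV^{\ge a}/\cV^{>a}$ with $\fg$ so that the semisimple part of $g_0$ is $e(\lambda)$.

The limit Hodge filtration is a point of a flag variety of $G$ fixed by $e(\lambda)$. So it is split by a rational cocharacter $\mu(\rho)$ of $Z_\lambda:=Z_G(e(\lambda))$. This cocharacter represents the Hodge type, and we conjugate it into $\ft$ under $Z_\lambda$. The nilpotent part of the residue induces an element $R(\rho)\in\Lie Z_\lambda$ of degree $-1$. By strictness it has the same Jordan type as that nilpotent part. Off the root hyperplanes $Z_\lambda=L_0$, so $\bar\mu(\rho)\in\fa$ is well defined.

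\begin{theorem}\label{th:formula}
Fix a datum, and put $\psi(x)=x-\lfloor x\rfloor-\frac12$.
\begin{enumerate}
\item At every $\lambda\in\fa$ there is a solution, and at most one irreducible solution.
\item Off the walls, the solution is unique and irreducible, and its Hodge type is locally constant in $\lambda$.
\item Off the walls and the root hyperplanes,
\begin{equation}\label{formula}
\bar\mu=\frac12\sum_{\textup{labels}}\psi(\varpi(\lambda)+c)\,\overline{\varpi^\vee}-\frac12\sum_{\gamma\in\Phi'}\psi(\gamma(\lambda))\,\overline{\gamma^\vee}.
\end{equation}
\end{enumerate}
\end{theorem}

The proof is given in Section \ref{ss:pf}, after two preparations.

\subsection{Reducible solutions}
Let $M\supset T$ be a Levi subgroup of semisimple rank $r_M$, and let $g_1\in\mathcal C\cap M$ and $s'\in Ws$. Let $n_M$ be the number of positive roots of $M$ trivial on $s'$. Put $\epsilon_M=1$ if $G=E_8$ and $\alpha$ is a root of $M$, and $\epsilon_M=0$ otherwise. Define
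\[
d(M)=\tfrac12\rk(g_1-1\,|\,\fm)-r_M-n_M-\epsilon_M.
\]
By \eqref{dim}, $d(G)=0$.

\begin{lemma}\label{l:levi}
A maximal proper Levi subgroup $M$ with $d(M)\ge0$ has a type listed under $M_\varpi$, and satisfies $n_M=n$ and $\epsilon_M=d(M)=0$. There are $m$ choices of $s'$ modulo its Weyl group. Up to central factors, $g_1$ and $s'$ define either a datum for $[M,M]$, or a pseudo-reflection and a regular element in a group of type $A$.
\end{lemma}

\begin{proof}
Equivalently, fix $s'=s$ and classify, modulo $W_L$, the conjugate $\varpi$ of a fundamental weight that defines $M$. Then $n_M$ counts the positive roots of $L$ orthogonal to $\varpi$. For $D_4,D_5,G_2,C_2,C_3$ the claim is read off in standard coordinates.

In type $E$, a root element lies in one simple factor of $M$, and $\frac12\rk(g_1-1|\fm)=h-1$, where $h$ is the Coxeter number of that factor. So $d(M)\ge0$ leaves only the following cases.
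\[
\begin{array}{c|cc|cccc|ccccc}
G&\multicolumn{2}{c|}{E_6}&\multicolumn{4}{c|}{E_7}&\multicolumn{5}{c}{E_8}\\
M&D_5&A_5&E_6&D_6&A_6&D_5A_1&E_7&D_7&A_7&E_6A_1&D_5A_2\\ \hline
|\varpi|^2&\frac43&2&\frac32&2&\frac72&4&2&4&8&6&12\\
n_M\le&2&0&5&3&0&1&10&4&0&4&0
\end{array}
\]
A weight of $A_j$ orthogonal to exactly $i$ positive roots has squared length at least
\[
\begin{array}{c|cccccc}
i&0&1&2&3&4&6\\ \hline
A_1&1/2&0\\
A_2&2&2/3&&0\\
A_3&5&2&1&3/4&&0\\
A_4&10&26/5&14/5&2&6/5&4/5
\end{array}
\]
Project $\varpi$ to the factors of $L$. These bounds force equality for $n_M$ in the first column of each $G$, and exclude every other column except $E_6A_1$. There $i=2$ in both factors. Each projection then has squared length $14/5$ or at least $4$, so the two cannot add up to $6$.

The weights that remain are as follows. For $E_6$, they are the two $W_L$-orbits of size $6$ in each minuscule orbit. For $E_7$, they are the three orbits of size $12$, on which $\omega_4^\vee$ is $-1,0,1$. For $E_8$, they are the four orbits of size $50$. The roots of $L$ orthogonal to them form $2A_1$, $A_2+2A_1$ and $A_3+A_2+A_1$ respectively. In the first case the two factors move disjoint sets of weights in the $10$-dimensional representation of $D_5$, as our $D_5$ datum requires.

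For $F_4$, the element $g_1$ negates at most $3,4,1,2$ positive roots in $B_3$, $C_3$, $A_2\tilde A_1$, $\tilde A_2A_1$ respectively. Every root is orthogonal to some root of $L$, so only $C_3$ with $n_M=1$ survives. This happens for the long roots on which $\omega_2^\vee$ is $\pm1$. They form two orbits, and the orthogonal root is short.
\end{proof}

Below, a \emph{general} point of a hyperplane is one outside a suitable locally finite union of affine subspaces of codimension at least two in $\fa$.

\begin{lemma}\label{l:red}
A reducible solution at $\lambda$ can be conjugated into $M_\varpi$ for some label $(\varpi,s')$, with $g_0\in e(\lambda)V_0$ and $g_\infty$ conjugate to $s'$ in $M_\varpi$. In particular $\lambda$ lies on the wall of this label. At a general point of the wall, any such solution is irreducible in $M_\varpi$.
\end{lemma}

\begin{proof}
Let $S$ be a maximal torus of the centralizer of $\rho$. It fixes a point in the fiber of \eqref{spr} over $g_0$. So we may assume that $S\subset T$ and $g_0\in e(\lambda)V_0$. Then $\rho$ is irreducible in $M=Z_G(S)$.

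If $g_1=1$, then $M=T$ and any label $(\varpi,g_\infty)$ will do. Otherwise apply \eqref{euler} to $[\fm,\fm]$. The class of $g_0$ in $M$ has dimension at most $\dim M/(M\cap L_0)$, so $d(M)\ge0$.

Let $M_1\supset M$ be maximal among proper Levi subgroups with $d\ge0$, and let $q$ be its corank. We have $\fg/\fm_1=\bigoplus\fm'/\fm_1$, where $M'\supset M_1$ runs over the Levi subgroups of corank $q-1$. Hence
\[
q-d(M_1)=\sum_{M'}\bigl(d(M')-d(M_1)+1\bigr).
\]
If $q\ge2$, each term on the right is at most $-d(M_1)\le0$, which is impossible. So $q=1$, and Lemma \ref{l:levi} applies to $M_1=M_\varpi$. The equation of the wall is $\varpi(g_0g_1g_\infty)=1$. For $E_8$ it excludes $\varpi=\pm\alpha$, since $\varpi(s')\ne1$. As $\epsilon_{M_1}=0$, we may take $(\varpi,\alpha)=1$.

Finally, every character of $M$ is trivial on $g_0g_1g_\infty$. If $M\ne M_\varpi$, this confines $\lambda$ to codimension two, unless $G=E_8$, $M$ is the group of type $E_6$ orthogonal to $\alpha$ and $\varpi$, and $\alpha(s')=1$. In that case $n_M$ is $3+4$ or $6+1$, according to the factor $A_4$ containing $\alpha$. This gives $d(M)<0$, a contradiction.
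\end{proof}

\begin{lemma}\label{l:local}
Let $\rho$ be a solution at $\lambda_*$. Assume that $\rho$ is irreducible, or that $\lambda_*$ is a general point of a wall and lies on no root hyperplane. Then at every nearby $\lambda$ there is exactly one solution near $\rho$. In the irreducible case $s$ may vary as well.

In the reducible case, $H^0(\fg_\rho)=\CC\varpi^\vee$, and $H^1(\fg_\rho)$ is the sum of two lines on which $\varpi^\vee$ acts by nonzero integers $\pm j$.
\end{lemma}

\begin{proof}
Let $\cR$ be the space of quadruples $(\lambda,\tilde g_0,g_1,g_\infty)$ with product $1$, where $\lambda\in\fa_\CC$ is near $\lambda_*$ and $\tilde g_0$ lies in the source of \eqref{spr}. For fixed $\lambda$, the cokernel of the differential of the product map is dual to $H^0(\fg_\rho)$. So $\cR\to\fa_\CC$ is a submersion at every point with finite stabilizer, of relative dimension $\dim G$ by \eqref{dim}. This settles the irreducible case, also with $s$ as a parameter.

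In the reducible case, $\rho$ is irreducible in $M_\varpi$ and $g_0=e(\lambda_*)$. The centralizer $Z$ of $\rho$ lies in $L_0$ and has a maximal torus with Lie algebra $\CC\varpi^\vee$. This forces $Z\subset T$; for $E_8$, use $s_\alpha\varpi\ne\pm\varpi$. Thus $H^0$ and $H^2$ are lines, and $\dim H^1=2$ by \eqref{euler}. Since $d(M_\varpi)=0$, we have $H^1(\fm_\varpi)=0$. The description of $H^1(\fg_\rho)$ follows by duality.

As $\varpi|_\fa\ne0$, the space $\cR$ is smooth at $\rho$. Its Luna slice is an extension of $\ker(\varpi|\fa_\CC)$ by $H^1(\fg_\rho)$. Choose coordinates $(x,y,z)$ on it, where $Z$ scales $x$ and $y$ by inverse characters and $z$ is pulled back from $\fa_\CC$. The quotient by $Z$ has coordinates $(xy,z)$. Points with $x=y=0$ have values in $M_\varpi$, so
\[
\varpi(\lambda-\lambda_*)=xy\cdot u(xy,z)
\]
for some function $u$. The points $(x,0,0)$ with $x\ne0$ have finite stabilizer, so $\cR\to\fa_\CC$ is a submersion there. Hence $u(0,0)\ne0$, and the quotient is locally isomorphic to $\fa_\CC$.
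\end{proof}

\subsection{Limits of Hodge structures}

\begin{lemma}\label{l:limit}
Let $\rho_n$ be irreducible solutions at points $\lambda_n$ off the root hyperplanes, converging as in Lemma \ref{l:compact} to a solution $\rho$ at $\lambda$.
\begin{enumerate}
\item Suppose that at each puncture $\fg_{\rho_n}$ and $\fg_\rho$ have the same Jordan blocks of eigenvalue $1$. Then $\sum_i(-1)^i\dim\gr_F^pH^i(\fg_\rho)=0$ for all $p$.
\item For large $n$ there are $z_n\in Z_\lambda$ and $R_n\in\Lie Z_\lambda$ such that $z_n\mu(\rho_n)=\mu(\rho)$ and $z_nR_n\to R(\rho)$. Here $R_n$ has degree $-1$ for $\mu(\rho_n)$, and lies in the sum of the $\fg_{-\gamma}$ with $\gamma(\lambda_n-\lambda)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a=(a_x)\in\RR^3$ such that $e(-a_x)$ is not an eigenvalue of $\fg_\rho$ at $x$. The extensions $\cV^{>a}$ vary holomorphically with the representation near $\rho$. We first show that the Hodge subbundles $F_n^p$ converge to $F^p$ on all of $\PP^1$.

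Near a puncture they are given by holomorphic maps $f_n,f$ from a disc to a Grassmannian, with $f_n\to f$ away from the origin. With the area form representing the Pl\"ucker class,
\[
\deg F^p-\deg F^p_n=\sum_x\bigl(\operatorname{area}f_n-\operatorname{area}f\bigr)+o(1).
\]
By Fatou's lemma, $\limsup\deg F_n^p\le\deg F^p$ for each such $a$. These degrees are step functions of $a$ with bounded jumps, and the positions of the jumps converge. The average of the degree over $a\in[-1,0]^3$ is the parabolic degree, which is the integral of the curvature of the Hodge metric \cite{Si}. The curvature is uniformly dominated by the Poincar\'e area form, so the averages converge. Therefore $\deg F_n^p=\deg F^p$ for large $n$, for each such $a$. The areas then converge, no bubble forms, and $f_n\to f$ uniformly. Comparing different $a$, we see that the induced filtrations on the quotients $\cV^{>a}/\cV^{>a'}$ converge too.

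(1) By \cite{Zu} and \cite[\S2.3]{DS}, $H^*$ with its Hodge filtration is computed by the complex from $\cV^{\ge0}$ to the logarithmic forms whose residues lie in the image of the residue of the connection. The graded Euler characteristics depend only on the degrees and ranks of the Hodge bundles, and on the graded dimensions and graded ranks of the nilpotent residues on $\cV^{\ge0}/\cV^{>0}$. The degrees and dimensions converge by the above. The graded ranks are lower semicontinuous, and by strictness their sum is constant, so they converge as well. Now use $H^*(\fg_{\rho_n})=0$.

(2) Choose $a_0<\dots<a_t=a_0+1$ separating the exponents of $\rho$ at $0$. For large $n$, the space $\bigoplus\cV_n^{>a_i}/\cV_n^{>a_{i+1}}$ is a copy of the Lie algebra $\fg$, decomposed under $e(\lambda)$. Its Hodge filtration is an $e(\lambda)$-fixed point of the flag variety, and converges to that of $\rho$. The components of the fixed locus are $Z_\lambda$-orbits. So these filtrations are conjugate under elements of $Z_\lambda$ tending to $1$.

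On the summand $\Lie Z_\lambda$, the lattice $\cV_n^{\ge0}$ cuts out the parabolic subalgebra with roots $\delta(\lambda_n-\lambda)\le0$. The cocharacter $\mu(\rho_n)$ is obtained by splitting the Hodge filtration inside this parabolic. Let $R_n$ be the element of degree $-1$ induced by the residue. It lies in the nilradical, because the residue of $\rho_n$ is semisimple and so is scalar on each $\cV_n^{\ge a}/\cV_n^{>a}$. The residues converge, which gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{th:formula}}\label{ss:pf}
We use induction on the rank. Assume first that no wall shares a hyperplane with the root hyperplanes. This holds for $E_8$, and for general $s$ in the other rows.

At a general point of its wall, each label carries exactly one solution in $M_\varpi$. This follows from Lemmas \ref{l:levi} and \ref{l:red} and part (1) for $[M_\varpi,M_\varpi]$. In type $A$ we use instead Levelt's theorem \cite[Theorem 3.5]{BH}: if $g_0$ and $g_\infty^{-1}$ have prescribed disjoint spectra and $g_1$ is a pseudo-reflection, the triple exists and is unique up to conjugacy.

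\subsubsection{Crossing a root hyperplane}
Follow a solution through a general point $\lambda$ of the hyperplane of $\gamma$, in the direction in which $\gamma$ increases. We claim that $\bar\mu$ jumps by $\overline{\gamma^\vee}$.

The solution at $\lambda$ is irreducible, so $g_0\in\mathcal C(\lambda)$. The simple factor of $Z_\lambda$ containing $\gamma$ is $\SL_2$ with $\gamma=e_1-e_2$, or $\SL_3$ with $\gamma=e_1-e_3$ and $\alpha=e_2-e_3$. In its standard representation $R(\rho)$ has rank one, and maps degree $b+1$ to degree $b$ for some $b$.

Apply Lemma \ref{l:limit}(2). After the crossing, $R_n$ kills all basis vectors but the first, so $e_1(\mu)=b+1$. Before the crossing, its image is the first basis line, so $e_1(\mu)=b$. The central component of $\mu$ is unchanged. This proves the claim.

\subsubsection{Crossing a wall}
If the solution on the wall is irreducible, $\bar\mu$ does not jump, by Lemma \ref{l:limit}(2) and the uniqueness of $\xi$. Otherwise the limits from the two sides are Hodge structures $\xi^\pm$ on one reducible $\rho$. Then $\xi^+-\xi^-=\kappa\varpi^\vee$ for some $\kappa$, and $\bar\mu$ jumps by $\kappa\overline{\varpi^\vee}$.

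For both structures, $H^0(\fg_\rho)$ has Hodge degree $0$ and $H^2(\fg_\rho)$ has Hodge degree $1$. By Lemma \ref{l:limit}(1), the two lines of $H^1(\fg_\rho)$ have degrees $0$ and $1$ in some order. Passing from $\xi^-$ to $\xi^+$ shifts these degrees by $\pm j\kappa$. Hence $|\kappa|\le1$.

\subsubsection{Adding the jumps}
Choose $v\in\fa$ in the coroot lattice, killed by no $\varpi$ and no $\gamma\in\Phi'$. Take a line $\lambda_0+\RR v$ that meets the hyperplanes only at general points. By Lemmas \ref{l:compact} and \ref{l:local}, the number $\nu$ of solutions is finite and constant along it. The line meets a wall, so $\nu\ge1$.

The sum of $(\bar\mu,v)$ over the solutions at $\lambda_0+tv$ is a step function of $t$ with period $1$. In one period, the root hyperplanes raise it by $\nu Q$, where
\[
Q=\tfrac12\sum_{\gamma\in\Phi'}\gamma(v)(\gamma^\vee,v)>0.
\]
The walls lower it by at most $\frac12\sum_{\text{labels}}\varpi(v)(\varpi^\vee,v)$, which equals $Q$ by \eqref{sumrule}. So $\nu=1$, and $\kappa=-1$ at every wall crossed with $\varpi$ increasing.

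By \eqref{sumrule}, the right side of \eqref{formula} is locally constant. We have just shown that it has the same jumps as the left side. The difference of the two sides is thus constant. It is equivariant under $W$ (under $W(E_7)$ for $E_8$), so it vanishes.

Now let $(\lambda,s)$ be arbitrary. Lemma \ref{l:compact} gives a solution. Two irreducible solutions would deform to general parameters by Lemma \ref{l:local}, so there is at most one. Part (2) follows from Lemmas \ref{l:red} and \ref{l:compact} and the uniqueness of $\xi$. Part (3) extends to all $s$ by Lemma \ref{l:limit}(2). \qed

\section{Construction of the motives}

\subsection{Geometric origin}
An irreducible complex local system is \emph{of geometric origin} if, on a dense open set, it is a summand of $R^if_*\CC$ for some smooth projective $f$. A complex is of geometric origin if its perverse constituents are middle extensions of such local systems. This class is stable under the six operations.

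\begin{theorem}[F\ae rgeman]\label{th:origin}
Let $\cE$ be an irreducible local system of rank at least two on $U$, with quasi-unipotent local monodromy. Suppose that its algebraic monodromy group $G$ is connected and semisimple, and that $H^1(\fg)=0$. Then $\cE$ is of geometric origin.
\end{theorem}

We prove this in Section \ref{ss:pforigin}.

\subsection{Rationality and descent}

\begin{prop}\label{p:descent}
Let $G$ be exceptional, and let $\rho$ be a Zariski dense solution at $\lambda$, with $e(\lambda)$ and $s$ of finite order. For $E_8$ assume that $[Z_\lambda,Z_\lambda]$ is simple. Assume also the following for every $c$ prime to these orders: the classes of $e(\lambda)^c$ and $s^c$ are those of $e(\lambda)$ and $s$ if $\zeta\mapsto\zeta^c$ fixes $k$, and are their images under the diagram automorphism otherwise. Then:
\begin{enumerate}
\item The adjoint monodromy lies in $\bG(\QQ)$ for a $\QQ$-form $\bG$ of $G^{\mathrm{ad}}$. Let $\VV$ be the resulting $\QQ$-form of $\fg_\rho$.
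\item There is a smooth projective $f:X\to U'$ over a dense open $U'\subset U_\QQ$ such that $\VV|_{U'}$ is a summand of $\HH\otimes\HH^\vee$, where $\HH=\bigoplus R^if_*\QQ$. For $x\in U'(k)$, the fiber $\VV_x$ is a submotive, and its Galois group is contained in $\bG$.
\item For every $x\in U(k)$, the fibers of $\VV$ and of its $\ell$-adic versions are the realizations of a motive $M_x$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Give $G$ its split $\QQ$-structure. An automorphism of $\CC$ takes $\rho$ to an irreducible solution for some $(c\lambda,s^c)$. By Theorem \ref{th:formula}(1), this solution is $\rho$ up to an automorphism of $G$. So the traces on $\fg$ are rational. A Zariski dense subgroup of an adjoint group is defined over its adjoint trace field \cite{Vi}, which gives $\bG$.

(2) Let $\cE$ come from a faithful irreducible representation of $G$. By Theorem \ref{th:origin} it occurs in $\HH_\CC$ for some $f$. By spreading out and specializing, we may take $f$ over a number field. After shrinking $U'$, we regard $f$ as a family over $U'_\QQ$. Taking fiber products, we arrange that $\HH_\CC$ also contains the Legendre local system $\cL$, and all characters $\eta$ of $\pi_1(U(\CC))$ of order dividing $m_0$. Here $m_0$ kills all local eigenvalues of $\HH$ at $0,1,\infty$.

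We work in Nori's category of mixed motives, with Galois group $\cG$. Cup products, restrictions and proper push-forwards are morphisms there, and its pure objects are Andr\'e's motives \cite[Chapters 9, 10]{HM}.

Let $\TT$ be a tensor power of $\HH$; it is the cohomology of a fiber power $X'\to U'$. The invariants in $\TT_x$ form a submotive, namely the image of $H^*(X')$. Likewise the algebra $A=\End(\TT)$ is a submotive of $\End(\TT_x)$. Hence $\cG$ normalizes the algebraic monodromy group $\bH$ of $\HH$, which is reductive. For $g\in\cG(\CC)$ and a representation $V$ of $\bH_\CC$, let $V^g$ be the conjugate representation.

For a finite subscheme $D\subset\PP^1_\QQ$, let $\TT_D$ be the sum of the local coinvariants at the points of $D(\CC)$. We claim that $\TT_D$ is a motive on which $A$ acts by a morphism of motives. Shrink $U'$ so that it avoids $D$ and $U'\cup D$ is affine. Extend $X'$ to a smooth variety $X''$ projective over $U'\cup D$. By the decomposition theorem, $\TT_D(-1)$ is the cokernel of $H^*(X'')\to H^*(X')$. It is a quotient of
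\[
H^1(U',\TT)=\ker\bigl(H^*(X')\to\TT_x\bigr),
\]
on which $A$ acts through the correspondences in $H^*(X'\times_{U'}X')$. This proves the claim. Applying it to idempotents of $A_\CC$ gives
\begin{equation}\label{coinv}
\dim V_D=\dim (V^g)_D\quad\text{for all }V\text{ and }D.
\end{equation}

With $D=U-U'$, this shows that $\rho^g$ is unramified on $U$. We have $\cL^g\cong\cL$ and $\eta^g=\eta^c$, where $c^{\pm1}$ is the cyclotomic character of $g$ modulo $m_0$. At $y=0,1,\infty$, the dimensions of the coinvariants of all $V\otimes\eta\otimes\mathrm{Sym}^j\cL$ determine the local Jordan form of $V$. So \eqref{coinv} shows that, in every representation of $G$, the local monodromy of $\rho^g$ at $y$ has the Jordan form of $g_y^c$. This determines its semisimple part and the dimension of its centralizer. Thus $\rho^g$ is a solution for $(c\lambda,s^c)$; for $E_8$ we use that $[Z_\lambda,Z_\lambda]$ has only one subregular unipotent class.

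By uniqueness, $\rho^g$ differs from $\rho$ by an automorphism of $G$, which is inner if $g$ fixes $k$. Identify $\VV_x$ with the ideal of $\Lie\bH\subset\End(\HH_x)$ that maps isomorphically to $\Lie\bG$. This ideal is then stable under $\cG$, and the subgroup fixing $k$ acts on it through $\bG$. The same argument, carried out over $k$, applies to each $x\in U'(k)$.

(3) The projector onto $\VV$ that is orthogonal for the trace form is flat and $\cG$-invariant. Apply it to the motive $(\HH\otimes\HH^\vee)_D$, formed over $k$ with $D=\{x\}$. The image has the required realizations. Its Hodge structure $\VV_x$ is pure, so it is an Andr\'e motive.
\end{proof}

\subsection{Proof of Theorem \ref{th:origin}}\label{ss:pforigin}

\subsubsection{The unramified theory}
Let $Y$ be a smooth projective complex curve of genus at least two. Let $\Bun$ and $\LS$ be the stacks of vector bundles and of flat bundles of rank $n$ on $Y$. We use two theorems.
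\begin{itemize}
\item (Drinfeld--Gaitsgory \cite[\S4.5]{Ga2}.) The Hecke action on $D$-modules on $\Bun$, integrated over powers of $Y$, factors through an action $\star$ of $\mathrm{QCoh}(\LS)$.
\item (\cite{FGV,Ga1}; see also \cite[\S11]{FR}.) Each irreducible $\sigma\in\LS$ has a nonzero holonomic eigensheaf $\mathcal A_\sigma$, so that $P\star\mathcal A_\sigma\cong P|_\sigma\otimes\mathcal A_\sigma$.
\end{itemize}
By an \emph{operation} we mean a rule
\[
\tau\mapsto\Theta(\tau)=R\Gamma\bigl(Y^q,\mathcal K\otimes(\tau_{V_1}\boxtimes\dots\boxtimes\tau_{V_q})\bigr),
\]
where $\mathcal K$ is of geometric origin and the $V_i$ are representations of $\GL_n$. Let $\mathcal Z_\sigma$ be the set of $\tau$ such that $\dim H^*\Theta(\tau)\ge\dim H^*\Theta(\sigma)$ for every operation $\Theta$.

\begin{lemma}\label{l:jump}
If $\sigma$ is irreducible and isolated in $\mathcal Z_\sigma$, then $\sigma$ is of geometric origin.
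\end{lemma}

\begin{proof}
Call a perfect complex $P$ on $\LS$ \emph{good} if $P\star-$ preserves the complexes whose pullbacks to varieties are of geometric origin. Good complexes are stable under sums, shifts, tensor products and summands. An operation $\Theta$ gives the fibers of a good complex $P_\Theta$, which acts as a Hecke functor integrated against $\mathcal K$.

The fiber of $P_\Theta\oplus P_\Theta[1]$ at $\tau$ has superdimension $(d|d)$, where $d=\dim H^*\Theta(\tau)$. The Schur functor of the $b\times b$ square is nonzero on it exactly when $d\ge b$. So each condition defining $\mathcal Z_\sigma$ cuts out the support of a good complex. Finitely many conditions suffice near $\sigma$. Their tensor product is a good complex with $\sigma$ isolated in its support. It therefore has a nonzero good summand $P$ supported at $\sigma$.

Let $\delta$ be the $!$-direct image of $\CC$ from a point where the $!$-fiber of $\mathcal A_\sigma$ is nonzero. Then $\cF=P\star\delta$ is of geometric origin. It is nonzero, because
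\[
R\Hom(\cF,\mathcal A_\sigma)=(P|_\sigma)^\vee\otimes R\Hom(\delta,\mathcal A_\sigma).
\]
Apply to $\cF$ the Hecke functor of the standard representation, which is conservative. Restricting to a suitable point of $\Bun$ gives a nonzero complex of geometric origin on $Y$. Now $P$ is a finite extension of shifted sheaves on the residual gerbe of $\sigma$. Hence this complex is a finite extension of complexes $C\otimes\sigma$, with $C$ a complex of vector spaces. All its constituents are therefore $\sigma$.
\end{proof}

\subsubsection{Removing the Jordan blocks}
Let $E$ be a fiber of $\cE$. Choose a vector $v$, in a sum of spaces $(E^*)^{\otimes j}$ with $j\le a$, whose $\SL(E)$-orbit is closed and whose stabilizer is $G$. Change the coordinate so that $\infty$ is a smooth point of $\cE$. Let $U^\circ\subset\mathbb A^1$ be the complement of the singular points and of one further point.

For $\chi\in\QQ-\ZZ$, let $C_\chi(\cF)$ be the local system on $U^\circ$ with fibers
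\[
H^1_c\bigl(U^\circ-\{x\},\cF\otimes(x-y)^\chi\bigr).
\]
We use the following facts from \cite[Chapters 2, 3, 6]{Ka}.
\begin{itemize}
\item The functor $C_\chi$ is exact, and the middle convolution $MC_\chi$ is a quotient of it.
\item Along a large circle, the exponents of $C_\chi(\cF)$ are obtained from those of $\cF$ by adjoining zeros and then adding $\chi$.
\item If $\cF$ is irreducible of rank at least two, then $MC_\chi\cF$ is irreducible and $MC_{-\chi}MC_\chi\cF\cong\cF$. The local Jordan forms of $\cF$ determine those of $MC_\chi\cF$.
\item Suppose also that $\chi$ is general and that $1$ is not an eigenvalue at $\infty$. Then $MC_\chi$ does not lower the rank. It shortens the unipotent blocks at finite points by one, keeps the sizes of the other blocks, and creates only blocks of size one.
\end{itemize}

Put $\cE_0=\cE$ and $\cE_i=MC_{\chi_i}(\cE_{i-1}\otimes\eta_i)$. Here $\eta_i$ is a character of finite order that makes some block of size greater than one unipotent. Its exponent $l_i$ along a large circle can be chosen freely, thanks to the extra point. Put $b_i=l_1+\chi_1+\dots+\chi_{i-1}+l_i$, and choose $b_i$ and $\chi_i$ general in $(0,\frac1{2a})$.

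After finitely many steps, $\cE_q$ has finite local monodromies. Choose a cover $\pi:Y\to\PP^1$ of genus at least two, \'etale over $U^\circ$, that kills them. Let $\sigma$ be an irreducible summand of $\pi^*\cE_q$. Then $\cE_q$ is a summand of $\pi_*\sigma$. It remains to show that $\sigma$ is isolated in $\mathcal Z_\sigma$.

\subsubsection{Isolation}
Let $\tau_t$ be an analytic arc in $\mathcal Z_\sigma$ with $\tau_0=\sigma$. Consider any family of local systems on $U^\circ$ built from $\pi_*\tau_t$ and $\pi_*\tau_t^\vee$ by tensor products, twists of finite order and functors $C_\chi$. Its $R\Gamma_c$ is an operation. By semicontinuity $\dim H^2_c$ is constant for small $t$, for this family and for each of its direct summands. So invariant linear forms at $t=0$ extend to small $t$.

In particular the algebras $\End(\pi_*\tau_t)$ form a bundle. Lifting an idempotent gives summands $\cE_{q,t}$ of $\pi_*\tau_t$ that deform $\cE_q$. Their local monodromies have finite order, so are constant up to conjugacy. Undoing the middle convolutions and twists gives a deformation $\cE_{0,t}$ of $\cE$ with constant local Jordan forms. In particular $\cE_{0,t}$ has trivial determinant and extends to $U$.

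Undo the same steps with $C_{-\chi_i}$ in place of $MC_{-\chi_i}$. This gives a surjection $\widetilde\cE_t\to\cE_{0,t}$, where $\widetilde\cE_t$ is a summand of a family of the above kind. So the pullback of $v$ extends to an invariant form on the tensor powers of $\widetilde\cE_t$.

Along a large circle, the kernel of the surjection has only the exponents $-b_i$ and $-b_i-\chi_i$, which lie in $(-1/a,0)$. Hence for $j\le a$ the kernel of $\widetilde\cE_t^{\otimes j}\to\cE_{0,t}^{\otimes j}$ does not have the eigenvalue $1$ there. The invariant form therefore descends to an invariant tensor $v_t$ of $\cE_{0,t}$, close to $v$.

By Luna's slice theorem, an element close to $1$ conjugates the monodromy of $\cE_{0,t}$ into $G$. By Richardson's lemma its local classes in $G$ are those of $\cE$. Since $H^1(\fg)=0$, we get $\cE_{0,t}\cong\cE$, and so $\cE_{q,t}\cong\cE_q$. Thus $\tau_t$ is a summand of $\pi^*\cE_q$, and the arc is constant. Lemma \ref{l:jump} completes the proof. \qed

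\section{Local and global monodromy}

\subsection{Local monodromy and Hodge types}
We choose $s$ as follows. The constants $c$ are read off from the orbits found in Lemma \ref{l:levi}.
\[
\begin{array}{|c|c|c|c|c|c|}\hline
G&G_2&F_4&E_6&E_7&E_8\\ \hline
s&e(\omega_1^\vee/4)&e(\omega_2^\vee/4)&s_6&-e(\omega_4^\vee/6)&e(\omega_5^\vee/5)\\
c&\pm\frac14&\pm\frac14&-\frac18,-\frac38&\frac13,\frac12,\frac23&\frac15,\frac25,\frac35,\frac45\\ \hline
\end{array}
\]
Here $-1$ is the central involution of $E_7$. For $E_6$, the constants refer to the weights of $27=(3,\bar3,1)+(1,3,\bar3)+(\bar3,1,3)$, decomposed under $\SL_3^3$, and
\[
s_6=\bigl(1,\ \diag(p,p,p^{-2})^{-1},\ \diag(q,q,q^{-2})\bigr),\qquad p=e(-\tfrac18),\quad q=e(-\tfrac38).
\]
Its centralizer is $L$, since none of $p^3,q^3,p^{-1}q,p^2q,pq^2,p^2q^{-2}$ equals $1$.

For $G_{2(2)},F_{4(4)},E_{6(2)},E_{7(7)},E_{8(8)}$ we take $\lambda=0$. For the other forms we take the values below, where $\rho^\vee$ is half the sum of the positive coroots.
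\[
\begin{array}{|c|c|c|}\hline
G_\RR&\lambda&\text{Hodge type}\\ \hline
F_{4(-20)}&\frac17(3,2,1,0)&\omega_3^\vee\\
E_{6(-14)}&\frac1{13}\rho^\vee&\omega_1^\vee\\
E_{7(-5)}&\frac17(3,2,1,-1,-2,-3)\in\mathfrak{sl}_6&\text{in the coroot lattice}\\
E_{7(-25)}&\frac{20}{19}\rho^\vee&\omega_7^\vee\\
E_{8(-24)}&\frac{20}{19}\rho^\vee_{E_7}&\omega_8^\vee\\ \hline
\end{array}
\]
In the third row, $\SL_6\times\SL_3$ is the subgroup with $56=(6,3)+(\bar6,\bar3)+(\Lambda^3,1)$.

In each case the orders of $e(\lambda)$ and $s$ are coprime and $c\notin\ZZ$. So $\lambda$ is off the walls, and there is a unique solution $\rho$, which is irreducible.

\subsubsection{Rationality of the classes}\label{sss:rat}
We check the hypotheses of Proposition \ref{p:descent} on the classes.

Elements of order $4$ or $6$ are rational because $-1\in W$. The element $s\in E_8$ lies in the only class with centralizer $2A_4$. The Weyl group of $E_6$ exchanges $p$ and $q$, so $s_6^3$ is conjugate to $s_6$. The powers $s_6^5$ and $s_6^7$ are conjugate to $s_6^{-1}$, that is, to the image of $s_6$ under the diagram automorphism. The subgroup $\{1,3\}$ of $(\ZZ/8)^\times$ has fixed field $\QQ(\sqrt{-2})$.

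The elements of order $13$ in $E_6$ and $19$ in $E_7$ lie in the only regular classes of those orders, as one sees from Kac coordinates. The element of order $7$ in $\SL_6$ is rational there. For $F_4$, we have $2\lambda\equiv\frac17(-1,-3,2,0)\in W\lambda$ modulo the coroot lattice, and $2,-1$ generate $(\ZZ/7)^\times$. Finally, in the two $E_8$ cases $[Z_\lambda,Z_\lambda]$ is $E_8$ and $\SL_3$.

\begin{prop}\label{p:types}
In all ten cases the Hodge type $\mu$ is integral, it is as stated in the table, and $\mu(-1)$ is a Cartan involution of $G_\RR$.
\end{prop}

\begin{proof}
Once $\mu$ is known to be integral, $\mu(-1)\ne1$, because $\theta\ne0$. We identify weights with coweights in the simply laced types.

\emph{The case $\lambda=0$.} The nilpotent $R(\rho)$ is distinguished and has degree $-1$, so $\mu$ is half of its Dynkin cocharacter. For $G\ne E_8$ this is $\rho^\vee$, which gives the quasi-split form. For $E_8$ it is $\rho^\vee-\omega_4$. Its squared length $380$ is divisible by $4$, so $\mu(-1)$ has centralizer $D_8$.

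\emph{$F_{4(-20)}$.} In Bourbaki's coordinates $\rho^\vee=(8,3,2,1)$, and $\lambda$ lies in the closed fundamental alcove. No root exceeds $3/4$ on $\lambda$. So at nearby interior points, \eqref{formula} says that $\mu$ is $\rho^\vee$ minus the sum of the long roots $\beta$ with $\beta(\lambda)>1/4$. These roots are $e_1+e_2$, $e_1\pm e_3$, $e_1\pm e_4$, $e_2+e_3$ and $e_2\pm e_4$. Thus $\mu=(3,-1,1,1)$, which is conjugate to $\omega_3^\vee$. It is even on all long roots, so $\mu(-1)$ has centralizer $B_4$.

For the remaining cases, let $\Sigma_t$ be the sum of the weights of height greater than $t$ in the representation $27$ or $56$. Its coefficient of $\omega_i$ is the number of edges labelled $i$ that cross height $t$ in the weight diagram. We use that $\sum\varpi(v)\varpi=6v$, the sum being over the weights of $27$, or over half of those of $56$.

\emph{$E_{6(-14)}$.} The heights lie in $[-8,8]$, and \eqref{formula} becomes
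\[
\mu=\rho^\vee-\Sigma_{13/8}-\Sigma_{39/8}=\rho^\vee-(\omega_3+\omega_4+\omega_6)-(\omega_2+\omega_5)=\omega_1 .
\]

For $E_7$, the weight diagram gives
\begin{gather*}
\Sigma_0=2(\omega_2+\omega_5+\omega_7),\qquad \Sigma_2=\omega_2+\omega_3+\omega_4+\omega_6+\omega_7,\\
\Sigma_3=\omega_1+\omega_3+\omega_4+\omega_6+\omega_7,\qquad \Sigma_6=\omega_1+\omega_4+\omega_5,\\
\Sigma_9=\omega_2+\omega_3,\qquad\Sigma_{10}=\omega_4,\qquad\Sigma_{13}=\omega_7 .
\end{gather*}
A weight of positive height $19x$ has $0<x\le27/38$, and takes the value $x+\frac12$ modulo $\ZZ$ on $\frac{20}{19}\rho^\vee$. At this point the roots of $E_7$ contribute $\rho^\vee-\frac{18}{19}\rho^\vee$ to \eqref{formula}.

\emph{$E_{7(-25)}$.} The coefficient of such a weight is $\psi(x-\frac16)+\psi(x)+\psi(x+\frac16)$. This is $3x-\frac12$ for $x<\frac16$, and $3x-\frac32$ otherwise. So
\[
\mu=\rho^\vee-\tfrac12\Sigma_0-\Sigma_3=-\omega_7 .
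\]

\emph{$E_{8(-24)}$.} The roots with $(\gamma,\alpha)=1$ project to the weights of $56$. Since $\sum_{j=1}^4\psi(y+\frac j5)=\psi(5y)-\psi(y)$, the coefficient of a weight of positive height is
\[
\psi(5x+\tfrac12)-2\psi(x+\tfrac12)=3x-\lfloor5x+\tfrac12\rfloor+2\lfloor x+\tfrac12\rfloor .
\]
The weight of height $19/2$ puts $\lambda$ on one root hyperplane. On the two sides of it, $\bar\mu$ is $\rho^\vee_{E_7}-\Sigma_2-\Sigma_6-\Sigma_{13}$ plus $\Sigma_{10}$ or $\Sigma_9$. These two vectors are
\[
-\omega_7\qquad\text{and}\qquad\omega_2+\omega_3-\omega_4-\omega_7,
\]
of squared lengths $3/2$ and $2$.

The element $e(\xi)$ centralizes $\rho$. So $\mu$ is integral by the $E_8$ case of Proposition \ref{p:dense}, whose proof does not use the present result. Let $u,u'\in\ZZ$ be the values of $\alpha(\mu)$ on the two sides. The two cocharacters are conjugate by Theorem \ref{th:formula}(2), so $\frac32+\frac12u^2=2+\frac12u'^2$. Hence $u'=0$ and $\mu$ is a root. Then $\mu(-1)$ has centralizer $E_7A_1$.

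\emph{$E_{7(-5)}$.} Near $\lambda$, and modulo the coroot lattice, \eqref{formula} gives
\[
\mu\equiv\rho^\vee-\sum_{\varpi(\lambda)>0}b(\varpi(\lambda))\varpi,\qquad b(x)=\lfloor x+\tfrac13\rfloor+\lfloor x+\tfrac12\rfloor+\lfloor x+\tfrac23\rfloor .
\]
The values of $\varpi(\lambda)$ above $1/3$ are $6/7$ and $4/7$, once each, and $3/7$, eight times. The sum of the $b(\varpi(\lambda))$ is $3+2+8$, which is odd. The vector $\rho^\vee$ and all the $\varpi$ lie in the nontrivial coset, so $\mu$ is in the coroot lattice. Then $\mu(-1)$ is a non-central involution of the simply connected group, and has centralizer $D_6A_1$.
\end{proof}

\subsection{Global geometric monodromy}

\begin{prop}\label{p:dense}
In all ten cases the Zariski closure $H$ of the image of $\rho$ is $G$.
\end{prop}

\begin{proof}
The group $H$ is reductive with finite centralizer.

Suppose first that $G\ne F_4$. The closed normal subgroup generated by $g_1$ is connected. In the quotient $g_0=g_\infty^{-1}$, and the quotient is trivial because the orders of $e(\lambda)$ and $s$ are coprime. So $H$ is connected and semisimple. A long root element has Dynkin index one, so it lies in a single simple factor. Hence $H$ is simple of index one.

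Assume $H\ne G$. By Dynkin's classification \cite{Dy}, either $H$ lies in a proper subgroup of maximal rank, or $H$ is $F_4$ or $C_4$ in $E_6$. In the latter cases the representation $27$ would be self-dual on $s_6$, and it is not. In the former case, index one and the finiteness of the centralizer force that subgroup $H'$ to be simple. So $H'$ is
\[
A_2\subset G_2,\qquad A_7\subset E_7,\qquad A_8\subset E_8\qquad\text{or}\qquad D_8\subset E_8 .
\]
The first contains no regular unipotent element of $G_2$. For the others, \eqref{euler} applied to $\fh'$ shows that $g_\infty$ centralizes at most $0$, $0$ and $5$ positive roots of $H'$ respectively. But an element of order at most $6$ is not regular in $A_7$ or $A_8$, and an element of order $5$ centralizes at least $8$ positive roots of $D_8$. Hence $H=G$.

For $F_4$ with $\lambda=0$, the group $H^\circ$ contains a regular unipotent element. So it is $G$ or a principal $\mathrm{PGL}_2$ \cite{Dy}. The latter is its own normalizer, and its involutions are conjugate to $\rho^\vee(-1)\notin\mathcal C$. Hence $H=G$.

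In the last case, $\rho$ has values in $F_{4(-20)}$ and $|\mu|^2=12$, by the $F_4$ case of Proposition \ref{p:types}. This group has real rank one, and $g_0$ is not semisimple. So the real Lie algebra of $H$ is the sum of a compact algebra and a simple algebra $\fh_1$ of real rank one. The harmonic map lands in the symmetric space of $\fh_1$, so $\theta$ has values in $\fh_{1,\CC}$. The component of $\xi$ orthogonal to $\fh_{1,\CC}$ is then flat, hence zero. By the spanning argument of Lemma \ref{l:compact}, $\mu$ is $0$ or $1$ on suitable simple roots of $\fh_1$.

Suppose that $\fh_1$ is proper. By the classification of totally geodesic subspaces of the octonion plane \cite{Wo}, it is a standard $\mathfrak{so}(n,1)\subset\mathfrak{so}(8,1)$, or one of
\[
\mathfrak{so}(2,1)\subset\mathfrak{su}(2,1)\subset\mathfrak{sp}(2,1).
\]
For a standard $\mathfrak{so}(n,1)$, the eigenvalues of $\mu$ on $\CC^{n+1}$ form an unbroken string in which one parity occurs only once. So they lie in $\{0,\pm1\}$, and $|\mu|^2\le4$. For the first two algebras of the chain, $|\mu|^2\le|\rho^\vee_{\tilde A_2}|^2=4$. For $\mathfrak{sp}(2,1)$ the long simple root is compact, so $\mu$ vanishes on it, and $|\mu|^2\le2(2^2+1^2)=10$. Each bound contradicts $|\mu|^2=12$.
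\end{proof}

\subsection{Image of Galois representations}\label{ss:image}
We now prove Main Theorem \ref{main}. By Section \ref{sss:rat} and Proposition \ref{p:dense}, Proposition \ref{p:descent} applies in all ten cases. It gives $\bG$, $\VV$ and the motives $M_x$.

Since $\VV$ is absolutely irreducible, its Hodge structure is the one computed above. So $\bG_\RR=G_\RR$ by Proposition \ref{p:types}. If $G_\RR$ is split, then so is $\bG$. For $G_2$, $F_4$ and $E_8$ this is the Hasse principle, and for $E_7$ it holds because $\bG(\QQ)$ contains a regular unipotent element.

By Proposition \ref{p:descent}(2), both the geometric fundamental group and the decomposition group of a point of $U'(k)$ act on $\VV\otimes\QQ_\ell$ through $\bG(\QQ_\ell)$. This defines $\rho_\ell$ on $U'_k$, and it is unramified on $U_k$. Spread $f$ out over $\ZZ[1/N]$ so that $U'$ is dense in every fiber. By purity of the branch locus, $\rho_\ell$ extends to $U$ over $\cO_k[1/\ell N]$. It is tame along $0,1,\infty$ by Abhyankar's lemma. By the specialization theorem for tame fundamental groups, all geometric fibers have the same image. This proves (1), and (2) is Proposition \ref{p:descent}(3).

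Cadoret and Tamagawa \cite{CT} prove the following. Suppose that an $\ell$-adic representation of the fundamental group of a curve over a number field has geometric image with perfect Lie algebra. Then the image at all but finitely many rational points is open in the whole image. Here that Lie algebra is a nonzero ideal of $\Lie\bG_{\QQ_\ell}$, hence all of it. So $\rho_{\ell,x}$ has dense image for all but finitely many $x$. For such $x$ in $U'(k)$, the motivic Galois group of $M_x$ contains this image and is contained in $\bG$. It therefore equals $\bG$.

Finally, take a prime $p\nmid2\ell N$ and $x=1+p$. The inertia group at $p$ has the same image under $\rho_{\ell,x}$ as the tame inertia group at the puncture $1$, and this image is nontrivial. Each $\rho_{\ell,x}$ ramifies at only finitely many primes. So infinitely many isomorphism classes occur, which proves (3). \qed

\end{document}
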